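# Higher entropies and $L^2$-torsion for sofic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Thom proved that, for an amenable group, the $L^2$-torsion of a module equals the entropy of the dual algebraic action. Hayes showed that this equality is false for sofic groups. We define nonnegative higher entropies $h_0,h_1,\dots$, where $h_0$ is sofic topological entropy, and prove that $\rho^{(2)}=\sum_i(-1)^ih_i$ for every sofic group. For amenable groups the higher terms vanish, and we recover the Li–Thom theorem with exact error terms for its inequalities. We deduce Lück's conjecture on amenable normal subgroups for all sofic groups. We also prove the Lück–Sauer–Wegner conjecture on measure equivalence for sofic couplings, and in particular whenever one of the two groups is free-by-amenable.

## 1. Introduction

### Notation

Let $\Gamma$ be a countable group. For $f\in M_{c\times b}(\mathbb Z\Gamma)$, let $\mu_f$ be the spectral measure of $(f^*f)^{1/2}$, of total mass $b$. Put
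$$\operatorname{rk}f=\mu_f((0,\infty)),\qquad \log{\det}^+f=\int_{(0,\infty)}\log s\,d\mu_f(s).$$

A *complex* $C$ is a chain complex of left modules $C_i=(\mathbb Z\Gamma)^{1\times d_i}$, $i\ge0$, with differentials $y\mapsto yf_i$ and $f_0=0$. Put
$$b_i^{(2)}(C)=d_i-\operatorname{rk}f_i-\operatorname{rk}f_{i+1},\qquad \rho_k(C)=\sum_{i=1}^k(-1)^{i+1}\log{\det}^+f_i .$$
The complex is *$L^2$-acyclic* if all $b_i^{(2)}(C)$ vanish. If moreover $C_i=0$ for $i>k$, its *$L^2$-torsion* is $\rho^{(2)}(C)=\rho_k(C)$.

A module $M$ is of type $\mathrm{FL}_k$ if there is an exact sequence $C_k\to\dots\to C_0\to M\to0$ with the $C_i$ as above. It is of type FL if it has a resolution of finite length by such modules. Invariants of $M$ are those of a resolution. Invariants and finiteness properties of $\Gamma$ are those of the trivial module $\mathbb Z$.

### Previous results

Let $\Gamma$ be amenable and let $C$ be a partial resolution of $M$ of length $k$ with $b_0^{(2)}(C)=0$. Li and Thom [LT, Theorem 1.1] proved
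$$(-1)^kh(\widehat M)\ge(-1)^k\rho_k(C).\tag{1.1}$$
For $M$ of type FL with Euler characteristic zero they proved
$$h(\widehat M)=\rho^{(2)}(M).\tag{1.2}$$

The best previous result I know for sofic groups is due to Hayes [H, Theorem 1.1]. For a finitely presented module, the entropy is finite exactly when $b_0^{(2)}=0$. It is then at most $\log\det^+f_1$, with equality if $f_1$ is square. Hayes also showed that (1.2) fails for sofic groups, as does the addition formula used to prove it [H, Proposition 1.2, Theorem 1.3]. Gaboriau and Seward [GS] related the failure of the addition formula to cost and $\ell^2$-Betti numbers, using cochains with finite coefficients.

Two conjectures are closely connected with (1.2).

* Lück [L1, Conjecture 11.3] conjectured that a finite aspherical complex has vanishing $L^2$-torsion if its fundamental group has an infinite amenable normal subgroup $K$. For groups satisfying the determinant conjecture, this is known if $K$ is elementary amenable [W]. It is also known if $K$ and the quotient are of type FL, and more generally for subnormal series of this kind [LT, §6].
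* Lück, Sauer and Wegner [LSW, Conjecture 1.2] conjectured that $\rho^{(2)}(\Gamma)=c\,\rho^{(2)}(\Lambda)$ for $L^2$-acyclic groups with finite classifying spaces that are measure equivalent with index $c$. They proved this for *uniform* measure equivalence, assuming a measure-theoretic determinant conjecture.

### Higher entropies

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and a sofic approximation $\sigma_n:\Gamma\to\operatorname{Sym}(V_n)$, with $N=N_n=|V_n|\to\infty$. All limits in $n$, the notation $o(N)$, and the phrase "most $n$" refer to $\omega$. We regard permutations as matrices and extend $\sigma_n$ linearly to matrices over $\mathbb Z\Gamma$.

Let $\mathbb T=\mathbb R/\mathbb Z$. For $x\in\mathbb T^m$, let $|x|$ be the least Euclidean norm of a lift of $x$. For vectors in $\mathbb T^{dN}$ or $\mathbb R^{dN}$ put $\|x\|=|x|/\sqrt N$. Define
$$G=\prod_n\mathbb T^{V_n}\Big/\{(x_n):\lim\|x_n\|=0\}.$$
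This is a complete metric group and a left $\mathbb Z\Gamma$-module. For nonempty sets $S_n\subset\mathbb T^{dN}$, let $[S_n]\subset G^d$ be the image of $\prod S_n$. Let $U_r$ be the closed ball of radius $r$ about $0$ in $G^d$.

For a subset $S$ and a subgroup $T$ of $G^d$, put
$$\operatorname{ent}_r(S|T)=\inf\Big\{\lim\tfrac1N\log|F_n|\ :\ F_n\text{ finite},\ S\subset[F_n]+T+U_r\Big\},$$
and let $\operatorname{ent}(S|T)=\sup_{r>0}\operatorname{ent}_r(S|T)$.

The cochain complex $\operatorname{Hom}_{\mathbb Z\Gamma}(C,G)$ has terms $G^{d_i}$ and coboundaries $x\mapsto f_{i+1}x$.

**Definition.** The *$i$-th entropy* of $C$ is
$$h_i(C)=\operatorname{ent}\big(\{x\in G^{d_i}:f_{i+1}x=0\}\ \big|\ f_iG^{d_{i-1}}\big)\in[0,\infty].$$

Thus $h_i(M)$, defined for $M$ of type $\mathrm{FL}_{i+1}$, measures the size of $\operatorname{Ext}^i_{\mathbb Z\Gamma}(M,G)$.

For a matrix $f$ over $\mathbb Z\Gamma$, let $\mathcal L_n$ be the lattice of integer row vectors $u$ with $u\sigma_n(f)=0$. Put
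$$\kappa_t(f)=-\lim\frac1N\log\Big(t^{\operatorname{rank}\mathcal L_n}\sum_{u\in\mathcal L_n}e^{-\pi t^2|u|^2}\Big),\qquad \kappa(f)=\lim_{t\to0}\kappa_t(f).$$
We will see that the last limit exists, that $0\le\kappa(f)<\infty$, and that $\kappa(0)=0$. One can regard $\kappa(f)$ as a regularized logarithmic covolume of the lattices $\mathcal L_n$.

### New results

**Theorem A.** *Let $\Gamma$ be sofic and let $C$ be a complex.*

1. *Each $h_i(C)$ is a chain homotopy invariant. The number $h_0(C)$ is the sofic topological entropy, along $\omega$, of $\Gamma\curvearrowright\widehat{H_0(C)}$.*
2. *We have $h_i(C)<\infty$ if and only if $b_i^{(2)}(C)=0$. In that case*
$$h_i(C)=\log{\det}^+f_{i+1}-\kappa(f_i)-\kappa(f_{i+1}).$$
3. *If $b_i^{(2)}(C)=0$ for all $i<k$, then*
$$\sum_{i<k}(-1)^ih_i(C)=\rho_k(C)+(-1)^k\kappa(f_k).\tag{1.3}$$
*If $C$ is $L^2$-acyclic and $C_i=0$ for $i>k$, then $h_k(C)=0$ and*
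$$\boxed{\ \rho^{(2)}(C)=\sum_i(-1)^ih_i(C).\ }$$
4. *If $\Gamma$ is amenable and $M$ is of type $\mathrm{FL}_k$, then $h_i(M)=0$ for $0<i<k$.*

For amenable groups, sofic entropy is classical entropy [KL]. Parts 2 and 4 show that the higher $L^2$-Betti numbers of a resolution then vanish. So Theorem A contains (1.1) and (1.2), and the difference between the two sides of (1.1) is exactly $\kappa(f_k)$.

For general sofic groups, the case $k=1$ of (1.3) turns Hayes's upper bound into a formula for the entropy of every finitely presented algebraic action of finite entropy. The case $k=2$ gives the lower bound $h(\widehat M)\ge\rho_2(C)$ whenever $b_0^{(2)}=b_1^{(2)}=0$.

**Theorem B.** *Let $\Gamma$ be a sofic group with an infinite amenable normal subgroup. If $\Gamma$ is of type $\mathrm{FL}_{i+1}$, then $h_i(\Gamma)=0$. If $\Gamma$ is of type FL, then $\rho^{(2)}(\Gamma)=0$.*

No finiteness condition is imposed on the normal subgroup or on the quotient. This proves Lück's conjecture for sofic groups.

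**Theorem C.** *Let $\Gamma$ and $\Lambda$ be groups of type FL, with $\Gamma$ $L^2$-acyclic.*

1. *Let $\mathcal R$ be a sofic measure-preserving equivalence relation on a standard probability space $(Z,m)$. Let $X,Y\subset Z$ be Borel sets that each meet almost every class. Suppose $\mathcal R|_X$ and $\mathcal R|_Y$ are the orbit relations of free actions of $\Gamma$ and $\Lambda$. Then both groups are sofic and $L^2$-acyclic, and*
$$m(X)\,\rho^{(2)}(\Gamma)=m(Y)\,\rho^{(2)}(\Lambda).$$
2. *Suppose $\Gamma$ has a free normal subgroup with amenable quotient. If $\Gamma$ and $\Lambda$ are measure equivalent with index $c$, then $\rho^{(2)}(\Gamma)=c\,\rho^{(2)}(\Lambda)$.*

Part 1 requires no uniformity or integrability. Part 2 makes no assumption on the coupling, and applies for example to all free-by-cyclic groups of type FL.

**Example.** Let $\Gamma$ be the fundamental group of a noncompact finite-volume hyperbolic $3$-manifold. It has a finite $2$-dimensional classifying space and is $L^2$-acyclic, with $\rho^{(2)}(\Gamma)=-\mathrm{vol}/6\pi$ [LS]. Here $h_0(\Gamma)=0$ by Lemma 4.3, and $h_2(\Gamma)=0$ by Theorem A(3). Hence $h_1(\Gamma)=\mathrm{vol}/6\pi$ for every sofic approximation.

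I do not claim that each $h_i$ is independent of the approximation in general, nor either conjecture outside the cases stated.

The proof does not approximate Fuglede–Kadison determinants by determinants of the matrices $\sigma_n(f)$; that approximation can fail [K]. Following Hayes, we count approximate solutions. The new step is to compare this count, modulo coboundaries, with a Gaussian integral that can be evaluated.

## 2. Basic properties

Given closed subgroups $T_n\le\mathbb T^{dN}$, put $\operatorname{dist}_n(x,y)=\min_{z\in T_n}\|x-y+z\|$. Let $\operatorname{cov}(S,r)$ be the least number of closed $\operatorname{dist}_n$-balls of radius $r$ that cover $S\subset\mathbb T^{dN}$.

**Lemma 2.1.** *Let $S_n(1)\supset S_n(2)\supset\cdots$ be nonempty subsets of $\mathbb T^{dN}$, and let $S=\bigcap_k[S_n(k)]$. Then*
$$\operatorname{ent}(S\,|\,[T_n])=\sup_{r>0}\,\inf_k\,\lim\tfrac1N\log\operatorname{cov}(S_n(k),r).$$

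*Proof.* For "$\le$", take $F_n$ to be the set of centres of a cover of $S_n(k)$.

For "$\ge$", suppose $S\subset[F_n]+[T_n]+U_r$. It suffices to find $k$ such that, for most $n$, the balls of radius $2r$ about $F_n$ cover $S_n(k)$. Suppose there is none. Let $k_n$ be the largest $k\le n$ for which $S_n(k)$ has an uncovered point, and let $x_n$ be such a point. These are defined for most $n$, and $k_n\to\infty$. So $[x_n]\in S$. But $[x_n]$ has distance at least $2r$ from $[F_n]+[T_n]$, a contradiction. ∎

Call a homomorphism $G^d\to G^{d'}$ *admissible* if it is a uniform limit of maps, each induced by a sequence of integer matrices of bounded operator norm. Matrices over $\mathbb Z\Gamma$ are admissible.

**Lemma 2.2.** *If $\Psi$ is admissible, $\Psi T\subset T'$ and $S'\subset\Psi S+T'$, then $\operatorname{ent}(S'|T')\le\operatorname{ent}(S|T)$.*

*Proof.* Given $r$, choose $\Psi'$ induced by integer matrices $\Psi'_n$ of norm at most $L$, with $\sup_x\|\Psi x-\Psi'x\|\le r$. Suppose $S\subset[F_n]+T+U_{r/L}$, and write $x\in S$ accordingly as $y+z+u$. Then
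$$\|\Psi x-\Psi'y-\Psi z\|=\|\Psi(y+u)-\Psi'y\|\le2r.$$
So $S'\subset[\Psi'_nF_n]+T'+U_{2r}$. Hence $\operatorname{ent}_{2r}(S'|T')\le\operatorname{ent}_{r/L}(S|T)$. ∎

**Proof of Theorem A(1).** By Lemma 2.2, if an admissible cochain map is surjective on $H^i$, then the $i$-th entropy of its target is at most that of its source. This gives homotopy invariance. Applied to comparison maps, it also shows that $h_i(M)$ does not depend on the partial resolution.

Let $M=H_0(C)$, so that $\widehat M\subset\widehat{C_0}$, and let $(e_j)$ be the basis of $C_0$. For $\phi:V_n\to\widehat{C_0}$ and $y\in C_0$, put
$$\phi^*y=(\phi(v)(y))_{v}\in\mathbb T^{V_n},\qquad x_\phi=(\phi^*e_j)_j .$$
Sofic entropy can be computed with the dynamically generating pseudometric $|((\chi-\chi')(e_j))_j|$ on $\widehat M$; see [KL], [H]. For this pseudometric, $\phi:V_n\to\widehat M$ is an $(F,\delta)$-microstate if
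$$\sum_j\|\sigma_n(s)^{-1}\phi^*e_j-\phi^*(s^{-1}e_j)\|^2<\delta^2\qquad(s\in F),$$
and the distance between microstates $\phi,\psi$ is $\|x_\phi-x_\psi\|$.

Choose finite sets $F^{(k)}\uparrow\Gamma$. Let $S_n(k)$ be the set of $x_\phi$ for $(F^{(k)},1/k)$-microstates $\phi$. By definition, the sofic entropy along $\omega$ is the right side of Lemma 2.1 with $T_n=0$. (Only countably many limits are involved, so it is the usual sofic entropy of a subsequence of $(\sigma_n)$.) It remains to show that $S=\bigcap_k[S_n(k)]$ is the kernel of $f_1$ on $G^{d_0}$.

Let $x\in S$ and let $y$ be a row of $f_1$. Every microstate satisfies $\phi^*y=0$, so $\|yx\|\le\|y\|_{\ell^1}/k$ for all large $k$. Thus $f_1x=0$.

Conversely, let $x=[x_n]$ with $f_1x=0$. Define $\psi_n:V_n\to\widehat{C_0}$ by $\psi_n^*y=\sigma_n(y)x_n$. Then $[\psi_n^*y]=yx$, which vanishes for $y\in C_1f_1$. By compactness, every neighbourhood of $\widehat M$ contains a set
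$$\{\chi:|\chi(y)|\le\eta\text{ for all }y\in E\}$$
with $E\subset C_1f_1$ finite and $\eta>0$. So, for a compatible metric on $\widehat{C_0}$, the distance from $\psi_n(v)$ to $\widehat M$ tends to $0$ in probability.

Let $\phi_n(v)$ be a point of $\widehat M$ nearest to $\psi_n(v)$. By uniform continuity, $[\phi_n^*y]=yx$ for every $y\in C_0$. Hence $[x_{\phi_n}]=x$, and for each $k$ the map $\phi_n$ is an $(F^{(k)},1/k)$-microstate for most $n$. Thus $x\in S$. ∎

## 3. The entropy formula

We use the following standard facts for a matrix $f$ over the integral group ring of a sofic group [ES]; see also [H, §2].

* The matrices $\sigma_n(f)$ have bounded norm.
* Their singular value counting measures, divided by $N$, converge weakly to $\mu_f$.
* We have $\operatorname{rank}\sigma_n(f)/N\to\operatorname{rk}f$ and $\det^+f\ge1$.

### Periodic Gaussians

For $\xi\in\mathbb R^m$ put $\gamma_t(\xi)=e^{-\pi|\xi|^2/t^2}$. For $x\in\mathbb T^m$, let $\theta_t(x)$ be the sum of $\gamma_t$ over all lifts of $x$. Put $\vartheta(t)=\sum_{k\in\mathbb Z}e^{-\pi k^2/t^2}$, which decreases to $1$ as $t\downarrow0$.

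We need two inequalities, of a kind familiar from Banaszczyk [B]:
$$\theta_t(x+z)+\theta_t(x-z)\ge2e^{-\pi|z|^2/t^2}\theta_t(x),\tag{3.1}$$
$$\theta_t(x)\le e^{-3\pi|x|^2/(4t^2)}\,\theta_{2t}(x).\tag{3.2}$$
The second holds term by term. For the first, let $\zeta$ be a shortest lift of $z$, and sum the identity
$$\gamma_t(\xi+\zeta)+\gamma_t(\xi-\zeta)=2\gamma_t(\xi)\gamma_t(\zeta)\cosh(2\pi\langle\xi,\zeta\rangle/t^2)$$
over the lifts $\xi$ of $x$.

For an integer $m\times l$ matrix $A$, put
$$\theta_t^A(x)=\int_{\mathbb T^l}\theta_t(x+Ay)\,dy,\qquad I_A(t)=\theta_t^A(0).$$
Poisson summation gives
$$\theta_t^A(x)=t^m\sum_{u\in\mathbb Z^m,\ A^{\mathsf T}u=0}e^{-\pi t^2|u|^2}e^{2\pi\mathrm i\langle u,x\rangle}.\tag{3.3}$$

**Lemma 3.1.** *Let $A$ have rank $p$ and norm at most $L$, where $L\ge1$.*

(a) *The function $\theta^A_t$ is even, has nonnegative Fourier coefficients, and is at most $I_A(t)$. Moreover $I_A(2t)\le2^mI_A(t)$.*

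(b) *If $D=\min_y|x+Ay|$, then*
$$e^{-\pi D^2/t^2}\le\frac{\theta_t^A(x)}{I_A(t)}\le2^me^{-3\pi D^2/(4t^2)}.$$

(c) *The function $t^{-p}I_A(t)$ is nondecreasing in $t$ and lies between $L^{-p}$ and $\vartheta(t)^m$.*

*Proof.* Part (a) follows from (3.3).

For the lower bound in (b), let $z$ be a shortest element of $x+A\mathbb T^l$. Apply (3.1) at the point $Ay$, integrate over $y$, and use evenness. The upper bound follows from (3.2) and (a).

For (c), let $W=A\mathbb R^l$, let $H$ be the covolume of $W\cap\mathbb Z^m$ in $W$, and let $\Pi$ be the orthogonal projection onto $W^\perp$. Unfolding the integral gives
$$I_A(t)=H^{-1}\,t^p\sum_{w\in \Pi\mathbb Z^m}\gamma_t(w).$$
This proves monotonicity. It also proves the lower bound, since Hadamard's inequality for $p$ independent columns gives $H\le L^p$.

For the upper bound, note that $\theta_t$ is a product of $m$ functions of one variable, each with integral $t$ and maximum $\vartheta(t)$. Choose $p$ independent rows of $A$. They map Haar measure on $\mathbb T^l$ to Haar measure on $\mathbb T^p$. Bounding the other factors by $\vartheta(t)$ gives $I_A(t)\le t^p\vartheta(t)^{m-p}$. ∎

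For $A=\sigma_n(f)$, formula (3.3) shows that $\kappa_t(f)=-\lim\frac1N\log(t^{-p}I_A(t))$. By Lemma 3.1(c), $\kappa_t(f)$ increases to a finite nonnegative limit as $t\downarrow0$, and this limit is $0$ when $f=0$. Also
$$\lim\tfrac1N\log I_{\sigma_n(f)}(t)=(\operatorname{rk}f)\log t-\kappa_t(f).\tag{3.4}$$
Changing $o(N)$ rows of $\sigma_n(f)$ does not affect (3.4), because each one-variable factor of $\theta_t$ lies between $e^{-\pi/(4t^2)}$ and $\vartheta(t)$.

### Proof of Theorem A(2)

Put $b=d_i$, $c=d_{i+1}$ and $A=\sigma_n(f_i)$. Since $f_{i+1}f_i=0$, the product $\sigma_n(f_{i+1})A$ has $o(N)$ nonzero rows. Replace the corresponding rows of $\sigma_n(f_{i+1})$ by zero, and call the result $B$.

Then $BA=0$, and the matrices $B$ induce $f_{i+1}$ on $G^b$. Their normalized singular value measures converge to $\mu=\mu_{f_{i+1}}$. Let $L\ge1$ bound their norms.

Put $T_n=A\mathbb T^{d_{i-1}N}$ and $\mathcal Z_n(\eta)=\{x\in\mathbb T^{bN}:\|Bx\|\le\eta\}$. By Lemma 2.1,
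$$h_i(C)=\sup_{r>0}h(r),\qquad h(r):=\inf_{\eta>0}\lim\tfrac1N\log\operatorname{cov}(\mathcal Z_n(\eta),r).\tag{3.5}$$

For $0<\delta\le\varepsilon$, define a function and a probability measure on $\mathbb T^{bN}$ by
$$\Phi_\varepsilon=\frac{\theta^A_\varepsilon}{I_A(\varepsilon)},\qquad d\nu_\delta(x)=\frac{\theta_\delta(Bx)}{I_B(\delta)}\,dx.$$
Set
$$P_n=\int\Phi_\varepsilon\,d\nu_\delta,\qquad q(\varepsilon,\delta)=-\lim\tfrac1N\log P_n.$$
Informally, $P_n$ is the probability that a random approximate cocycle is close to a coboundary. We compute $q$ and then compare it with (3.5).

**Step 1: computing $q$.** Since $BA=0$, we have $P_n=J/(I_A(\varepsilon)I_B(\delta))$, where $J=\int\theta_\varepsilon(x)\theta_\delta(Bx)\,dx$. Unfolding and completing the square gives
$$
\begin{aligned}
J&=\sum_{k\in\mathbb Z^{cN}}\int_{\mathbb R^{bN}}\gamma_\varepsilon(\xi)\gamma_\delta(B\xi-k)\,d\xi\\
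&=\det(\varepsilon^{-2}+\delta^{-2}B^{\mathsf T}B)^{-1/2}\sum_{k\in\mathbb Z^{cN}}\exp\big(-\pi\langle(\delta^2+\varepsilon^2BB^{\mathsf T})^{-1}k,k\rangle\big).
\end{aligned}
$$
As $\delta^2+\varepsilon^2BB^{\mathsf T}\le(2L\varepsilon)^2$, the last sum lies between $1$ and $\vartheta(2L\varepsilon)^{cN}$.

The function $s\mapsto\log(\varepsilon^{-2}+\delta^{-2}s^2)$ is continuous on $[0,L]$. So $\frac1{2N}\log\det(\varepsilon^{-2}+\delta^{-2}B^{\mathsf T}B)$ converges to
$$-(b-\operatorname{rk}f_{i+1})\log\varepsilon-(\operatorname{rk}f_{i+1})\log\delta+\frac12\int_{(0,\infty)}\log\Big(s^2+\frac{\delta^2}{\varepsilon^2}\Big)d\mu(s).$$
Combining this with (3.4) for $A$ and $B$, we obtain
$$
\begin{aligned}
q(\varepsilon,\delta)={}&b_i^{(2)}(C)\log\frac1\varepsilon+\frac12\int_{(0,\infty)}\log\Big(s^2+\frac{\delta^2}{\varepsilon^2}\Big)d\mu(s)\\
&-\kappa_\varepsilon(f_i)-\kappa_\delta(f_{i+1})-e(\varepsilon,\delta),
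\end{aligned}
$$
where $0\le e(\varepsilon,\delta)\le c\log\vartheta(2L\varepsilon)$. By monotone convergence,
$$Q:=\lim_{\varepsilon\to0}\,\limsup_{\delta\to0}\,q(\varepsilon,\delta)$$
exists. It is infinite if $b_i^{(2)}(C)>0$. Otherwise it equals the finite number $\log\det^+f_{i+1}-\kappa(f_i)-\kappa(f_{i+1})$. It remains to prove $Q=h_i(C)$.

**Step 2: $Q\le h_i(C)$.** Fix $\varepsilon,r,\eta>0$. By (3.2) and Lemma 3.1(a), the complement of $\mathcal Z_n(\eta)$ has $\nu_\delta$-measure at most
$$\big(2^ce^{-3\pi\eta^2/(4\delta^2)}\big)^N.$$
For small $\delta$ this is at most $1/2$. Then some $\operatorname{dist}_n$-ball of radius $r$, with centre $y$ say, has measure at least $1/(2\operatorname{cov}(\mathcal Z_n(\eta),r))$.

Both $\Phi_\varepsilon$ and $\nu_\delta$ have nonnegative Fourier coefficients, so their convolution is largest at $0$. With Lemma 3.1(b) this gives
$$P_n\ge\int\Phi_\varepsilon(x-y)\,d\nu_\delta(x)\ge\frac{e^{-\pi r^2N/\varepsilon^2}}{2\operatorname{cov}(\mathcal Z_n(\eta),r)}.$$
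Take exponential growth rates, let $\delta\to0$, and then take the infimum over $\eta$. We get
$$\limsup_{\delta\to0}q(\varepsilon,\delta)\le h(r)+\frac{\pi r^2}{\varepsilon^2}\le h_i(C)+\frac{\pi r^2}{\varepsilon^2}.$$
Now let $r\to0$, and then $\varepsilon\to0$.

**Step 3: $h_i(C)\le Q$.** Fix $r,\eta>0$. Let $x_1,\dots,x_\ell$ be a maximal subset of $\mathcal Z_n(\eta)$ with pairwise $\operatorname{dist}_n$-distances greater than $r$. Then $\operatorname{cov}(\mathcal Z_n(\eta),r)\le\ell$. Cutting the torus into small cubes shows that $\ell\le R^N$, where $R$ depends only on $b$ and $r$.

Any point $x$ is within $r/2$ of at most one $x_j$. By Lemma 3.1(a) and (b),
$$\sum_j\Phi_\varepsilon(x-x_j)\le1+\big(2^bR\,e^{-3\pi r^2/(16\varepsilon^2)}\big)^N\le2,$$
provided $\varepsilon\le\varepsilon_0(b,r)$. On the other hand, evenness and (3.1) give
$$
\begin{aligned}
\int\Phi_\varepsilon(x-x_j)\,d\nu_\delta(x)&=\int\Phi_\varepsilon(x)\,\frac{\theta_\delta(Bx+Bx_j)+\theta_\delta(Bx-Bx_j)}{2I_B(\delta)}\,dx\\
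&\ge e^{-\pi\eta^2N/\delta^2}P_n .
\end{aligned}
$$
Summing over $j$ yields $\ell\,e^{-\pi\eta^2N/\delta^2}P_n\le2$. Hence $h(r)\le q(\varepsilon,\delta)+\pi\eta^2/\delta^2$. Let $\eta\to0$, then $\delta\to0$, then $\varepsilon\to0$. We obtain $h(r)\le Q$ for every $r$. ∎

### Proof of Theorem A(3)

Take the alternating sum of the identities in part 2 for $i<k$. The terms $\kappa(f_i)$ telescope and $\kappa(f_0)=0$, which gives (1.3).

Suppose that $C$ is $L^2$-acyclic and $C_i=0$ for $i>k$. Part 2 in degree $k$ reads $h_k(C)=-\kappa(f_k)$. Since $h_k(C)$ and $\kappa(f_k)$ are nonnegative, both vanish. ∎

## 4. Amenable subgroups

The following random-order construction is a standard substitute for Ornstein–Weiss quasitilings.

**Lemma 4.1.** *Let $K\le\Gamma$ be amenable, let $S\subset K$ be finite, and let $\eta>0$. There are a finite set $E\subset K$ and maps $t_n:V_n\to E$ with the following property. Put $c_n(v)=\sigma_n(t_n(v))v$. For most $n$, all but $\eta N$ points $v$ satisfy*
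$$c_n(\sigma_n(s)^{-1}v)=c_n(v),\qquad t_n(\sigma_n(s)^{-1}v)=t_n(v)s\qquad(s\in S).\tag{4.1}$$

*Proof.* Choose $E$ with $\sum_{s\in S}|E\triangle Es^{-1}|<\eta|E|/2$. Order $V_n$ uniformly at random, and let $t_n(v)$ be an element $t\in E$ minimizing $\sigma_n(t)v$.

For all but $o(N)$ points $v$, the following hold for every $s\in S$:

* the map $u\mapsto\sigma_n(u)v$ is injective on $E\cup Es^{-1}$;
* $\sigma_n(t)\sigma_n(s)^{-1}v=\sigma_n(ts^{-1})v$ for all $t\in E$.

For such $v$, the identities (4.1) hold for $s$ whenever the minimum over $E\cup Es^{-1}$ is attained in $E\cap Es^{-1}$. This fails with probability at most $|E\triangle Es^{-1}|/|E|$. Choose an order with at most the expected number of failures. ∎

**Proposition 4.2.** *If $K\le\Gamma$ is amenable, then $G$ is an injective $\mathbb ZK$-module.*

*Proof.* We verify Baer's criterion. Let $I\subset\mathbb ZK$ be a left ideal and let $\varphi:I\to G$ be $\mathbb ZK$-linear. We need $x\in G$ with $ax=\varphi(a)$ for all $a\in I$.

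As $I$ is a free abelian group, $\varphi$ lifts to additive maps $\varphi_n:I\to\mathbb T^{V_n}$. As $\mathbb T^{V_n}$ is divisible, each $\varphi_n$ extends additively to $\mathbb ZK$.

Let $I_0\subset I$ be finite and let $\eta>0$. Apply Lemma 4.1 to a set $S$ containing the supports of the elements of $I_0$, and put
$$x_n(v)=\varphi_n(t_n(v))(c_n(v)).$$
Let $a=\sum_sa_ss\in I_0$. If $v$ satisfies (4.1) and $t=t_n(v)$, then
$$(\sigma_n(a)x_n)(v)=\sum_sa_s\,\varphi_n(ts)(\sigma_n(t)v)=\big(\sigma_n(t)^{-1}\varphi_n(ta)\big)(v).$$
For each of the finitely many $t\in E$, linearity of $\varphi$ gives $\|\sigma_n(t)^{-1}\varphi_n(ta)-\varphi_n(a)\|\to0$. Hence $\lim\|\sigma_n(a)x_n-\varphi_n(a)\|\le\sqrt\eta$ for all $a\in I_0$.

Finally, enumerate $I=\{a^{(1)},a^{(2)},\dots\}$ and choose $x_n\in\mathbb T^{V_n}$ minimizing
$$\sum_j2^{-j}\|\sigma_n(a^{(j)})x_n-\varphi_n(a^{(j)})\|.$$
By the previous paragraph these minima tend to $0$. So $x=[x_n]$ is as required. ∎

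**Proof of Theorem A(4).** Taking $K=\Gamma$ gives $\operatorname{Ext}^i_{\mathbb Z\Gamma}(M,G)=0$ for $i>0$. So in degrees $0<i<k$ every cocycle is a coboundary, and $h_i(M)=0$. ∎

**Lemma 4.3.** *If $K\le\Gamma$ is infinite, then the group $G^K$ of fixed points satisfies $\operatorname{ent}((G^K)^d\,|\,0)=0$ for every $d\ge1$.*

*Proof.* Given $0<\eta<1$, choose a finite set $E\subset K$ with $(1-\eta)^{|E|}<\eta$. Select each point of $V_n$ independently with probability $\eta$. Then add every $v$ for which $\sigma_n(E)v$ contains no selected point. The expected size of the resulting set is at most $2\eta N+o(N)$. So there are sets $D_n$ of at most this size and maps $c_n:V_n\to D_n$ with $c_n(v)\in\{v\}\cup\sigma_n(E)v$.

If $[x_n]\in(G^K)^d$, then
$$\|x_n\circ c_n-x_n\|^2\le\sum_{t\in E}\|\sigma_n(t)^{-1}x_n-x_n\|^2\longrightarrow0.$$
Rounding the values of $x_n$ on $D_n$ to a grid gives
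$$\operatorname{ent}_r((G^K)^d\,|\,0)\le2\eta d\log\lceil\sqrt d/r\rceil .$$
Let $\eta\to0$. ∎

**Proof of Theorem B.** Let $K$ be an infinite amenable normal subgroup. By Proposition 4.2, $H^j(K;G)=0$ for $j>0$. The Lyndon–Hochschild–Serre spectral sequence shows that inflation
$$H^i(\Gamma/K;G^K)\longrightarrow H^i(\Gamma;G)$$
is an isomorphism. Inflation factors through $H^i(\Gamma;G^K)$. Therefore, for a partial resolution of $\mathbb Z$ of length $i+1$, every cocycle in $G^{d_i}$ lies in $(G^K)^{d_i}+f_iG^{d_{i-1}}$. Lemma 4.3 gives $h_i(\Gamma)=0$.

If $\Gamma$ is of type FL, this holds in all degrees. Theorem A(2) shows that $\Gamma$ is $L^2$-acyclic, and Theorem A(3) gives $\rho^{(2)}(\Gamma)=0$. ∎

## 5. Measure equivalence

We compare resolutions over a ring attached to the equivalence relation. This follows the homological approach of Sauer [S] and Thom [T] to Gaboriau's proportionality theorem for $L^2$-Betti numbers. The comparison maps are generally unbounded on $L^2$. They are nevertheless admissible on $G$, which is all that Lemma 2.2 needs.

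Let $\mathcal R$ be a countable measure-preserving Borel equivalence relation on $(Z,m)$. Let $[[\mathcal R]]$ be the semigroup of partial Borel isomorphisms with graph in $\mathcal R$, modulo null sets.

The relation is *sofic* if there are maps $\sigma_n$ from $[[\mathcal R]]$ to the partial permutations of finite sets $V_n$ that preserve products and inverses up to $o(N)$ points and satisfy
$$\lim\tfrac1N\operatorname{tr}\sigma_n(\phi)=m(\operatorname{Fix}\phi).$$
Equivalently, every finite subset of $[[\mathcal R]]$ has arbitrarily good models of this kind; see [EL] and [CGS, §3.6]. Fix such maps, with $N\to\infty$, and form $G$ as before.

### A ring acting on $G$

Let $\mathcal A$ be the ring of Borel functions $a:\mathcal R\to\mathbb Z$, modulo null sets, such that each row $a(z,\cdot)$ has finite support. The product is
$$(ab)(z,z'')=\sum_{z'}a(z,z')\,b(z',z'').$$
Identify $\phi\in[[\mathcal R]]$ with the indicator function of $\{(\phi z,z)\}$, and let $\mathcal A_0$ be the subring spanned by these elements. Write $1_E$ for the identity map of $E\subset Z$.

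**Lemma 5.1.** *The maps $\sigma_n$ make $G$ a left $\mathcal A$-module, and every matrix over $\mathcal A$ acts admissibly.*

*Proof.* Let $a=\sum_j k_j\phi_j\in\mathcal A_0$. The Hilbert–Schmidt norms satisfy
$$\lim\frac1N\Big\|\sum_jk_j\sigma_n(\phi_j)\Big\|_{HS}^2=\sum_{j,l}k_jk_l\,m(\operatorname{Fix}\phi_j\phi_l^{-1})=\int\sum_{z'}a(z,z')^2\,dm(z).$$
If $a=0$, the integer matrices on the left have $o(N)$ nonzero entries, so they induce zero on $G$. Hence $G$ is an $\mathcal A_0$-module. Also $\|1_Ex\|\le m(E)^{1/2}$ for all $x\in G$.

Let $a\in\mathcal A$, and call $E$ *good for $a$* if $1_Ea\in\mathcal A_0$. By the Feldman–Moore theorem, $\mathcal R$ is a countable union of graphs of automorphisms. Since rows are finite, there are good sets $E_k\uparrow Z$. For $l\ge k$,
$$\|(1_{E_l}a)x-(1_{E_k}a)x\|\le m(Z\setminus E_k)^{1/2}.$$
So $(1_{E_k}a)x$ converges uniformly in $x$. Call the limit $ax$. The map $x\mapsto ax$ is admissible, and $ax$ is the unique element of $G$ with $1_E(ax)=(1_Ea)x$ for every good $E$.

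Additivity in $a$ is clear. For multiplicativity, choose $E'$ good for $b$ and $E$ good for $a$, with $1_Ea=1_Ea1_{E'}$. Since the rows of $a$ are finite, $m(E)$ can be made arbitrarily close to $1$. Then
$$1_E(a(bx))=(1_Ea)(1_{E'}b)x=(1_Eab)x=1_E((ab)x).$$
Hence $a(bx)=(ab)x$. ∎

### Proof of Theorem C(1)

The action on $X$ gives a ring homomorphism $\mathbb Z\Gamma\to1_X\mathcal A1_X$. Let $C$ be a finite free resolution of $\mathbb Z$ over $\mathbb Z\Gamma$, and put
$$P^\Gamma=\mathcal A1_X\otimes_{\mathbb Z\Gamma}C.$$
Its terms $(\mathcal A1_X)^{1\times d_i}$ are finitely generated projective $\mathcal A$-modules.

For a countable abelian group $D$, let $L^0(Z,D)$ be the group of Borel maps $Z\to D$ modulo null sets. This is an exact functor of $D$.

Choose a Borel retraction $p:Z\to X$ with graph in $\mathcal R$. Because the action is free, the formula
$$a\longmapsto\Big(z\mapsto\sum_{s\in\Gamma}a(z,s^{-1}p(z))\,s\Big)$$
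defines an isomorphism $\mathcal A1_X\cong L^0(Z,\mathbb Z\Gamma)$ of right $\mathbb Z\Gamma$-modules. So $P^\Gamma\cong L^0(Z,C)$ is a resolution of $L^0(Z,\mathbb Z)$.

Its augmentation sends $a\otimes y$ to the function of row sums of $a$, multiplied by the image of $y$ in $\mathbb Z$. This map is $\mathcal A$-linear for the action $(a\xi)(z)=\sum_{z'}a(z,z')\xi(z')$ on $L^0(Z,\mathbb Z)$. That module depends only on $\mathcal R$.

The same construction for $\Lambda$ gives a projective resolution $P^\Lambda$ of the same module. Hence $P^\Gamma$ and $P^\Lambda$ are chain homotopy equivalent, through maps given by matrices over $\mathcal A$. By Lemmas 5.1 and 2.2, the complexes $\operatorname{Hom}_{\mathcal A}(P^\Gamma,G)$ and $\operatorname{Hom}_{\mathcal A}(P^\Lambda,G)$ have the same entropy of cocycles modulo coboundaries in every degree.

The first of these complexes has terms $(1_XG)^{d_i}$ and coboundaries $f_{i+1}$. Let $X_n$ be the fixed-point set of $\sigma_n(1_X)$, so that $|X_n|/N\to m(X)>0$. Up to $o(N)$ points, $\sigma_n(1_X)$ is the identity of $X_n$, and each $\sigma_n(s)$ with $s\in\Gamma$ is a permutation of $X_n$. By freeness, these permutations form a sofic approximation of $\Gamma$.

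The module associated with this approximation is $1_XG$, with the norm rescaled by a constant. The covering sets in the definition of entropy may be projected to the coordinates in $X_n$. So the only remaining difference is the normalization by $N$ instead of $|X_n|$. The same holds for $\Lambda$. Therefore, for these two sofic approximations,
$$m(X)\,h_i(\Gamma)=m(Y)\,h_i(\Lambda)\qquad\text{for all }i.$$
Theorem A(2) shows that $\Lambda$ is $L^2$-acyclic. Taking alternating sums and applying Theorem A(3) completes the proof. ∎

### Proof of Theorem C(2)

Let $\Omega$ be a coupling of index $c$. After taking a product with a free probability-preserving action, we may assume that $\Gamma\times\Lambda$ acts freely. Put
$$X=\Omega/\Lambda,\qquad Y=\Omega/\Gamma,\qquad Z=X\sqcup Y,$$
and normalize the induced measure $m$ on $Z$. Then $c=m(Y)/m(X)$.

Let $\mathcal R$ relate two points of $Z$ if they come from the same $\Gamma\times\Lambda$-orbit. It preserves $m$, and its restrictions to $X$ and $Y$ are the orbit relations of free actions of $\Gamma$ and $\Lambda$. By part 1, it suffices to show that $\mathcal R$ is sofic.

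Let $F\lhd\Gamma$ be free with $\bar\Gamma=\Gamma/F$ amenable. Choose $p:Z\to X$ as above. For $(z,z')\in\mathcal R$, let $\alpha(z,z')\in\bar\Gamma$ be the image of the unique $s\in\Gamma$ with $p(z)=s\,p(z')$. Define a relation $\widetilde{\mathcal R}$ on $Z\times\bar\Gamma$ by
$$(z',g)\sim(z,\alpha(z,z')g).$$
It preserves the product of $m$ with counting measure.

The set $X\times\{1\}$ meets every class of $\widetilde{\mathcal R}$. The restriction to this set is the orbit relation of a free action of $F$, so it is treeable. Treeability passes from a complete section to the whole relation, and from a relation to its restrictions [JKL, §3]. Hence, for each finite $E\subset\bar\Gamma$, the restriction of $\widetilde{\mathcal R}$ to $Z\times E$ is treeable. It is therefore sofic [EL, Theorem 4].

Each $\phi\in[[\mathcal R]]$ lifts to $\tilde\phi(z,g)=(\phi z,\alpha(\phi z,z)g)$. Lifting preserves products and inverses, and $\operatorname{Fix}\tilde\phi=\operatorname{Fix}\phi\times\bar\Gamma$.

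Let $(E_j)$ be a Følner sequence in $\bar\Gamma$. Restrict $\tilde\phi$ to those points of $Z\times E_j$ that it maps into $Z\times E_j$. The proportion of points discarded is
$$\int_{\operatorname{dom}\phi}\frac{|\alpha(\phi z,z)E_j\setminus E_j|}{|E_j|}\,dm(z),$$
which tends to $0$ by dominated convergence. So these restrictions preserve normalized traces and inverses, and asymptotically preserve products.

Composing them with finite models of $\widetilde{\mathcal R}|_{Z\times E_j}$ gives arbitrarily good models of every finite subset of $[[\mathcal R]]$. Thus $\mathcal R$ is sofic. ∎
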